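# The exact arithmetic condition in Siegel's linearization theorem in several variables

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, in every dimension, the diagonal linear parts for which every holomorphic germ of a map, or of a vector field, is holomorphically linearizable. The condition is that Siegel's classical majorant grows at most exponentially. Equivalently, an explicit decreasing sequence of convex sets has nonempty intersection. In one variable this is the Brjuno–Yoccoz theorem. For maps in dimension at least 2, and vector fields in dimension at least 3, the condition is strictly weaker than Brjuno's. This disproves Herman's conjecture that Brjuno's condition is optimal in all dimensions.

## 1. Introduction

Fix $\alpha\in\mathbb C^n$. We treat two settings together.

- **Maps:** holomorphic germs $\Lambda z+O(z^2)$ at $0\in\mathbb C^n$, where $\Lambda=\operatorname{diag}(e^{2\pi\mathrm i\alpha_j})$. Put $Z=\mathbb Z$.
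- **Vector fields:** holomorphic germs $\sum\alpha_jz_j\partial_j+O(z^2)$. Put $Z=\{0\}$.

Call $\alpha$ *stable* if every such germ is holomorphically conjugate to its linear part.

Write $\mathbb N=\{0,1,\dots\}$, and let $e_1,\dots,e_n$ be the standard basis. For a vector $a$, let $|a|=a_1+\dots+a_n$ be the signed sum, and let $a^+$ be the coordinatewise positive part. Put
$$\mathcal N=\{k-e_j:\ k\in\mathbb N^n,\ |k|\ge2,\ 1\le j\le n\},\qquad d(a)=\operatorname{dist}(a\cdot\alpha,Z).$$
A resonant monomial cannot be removed even formally. We therefore assume throughout that $\alpha$ is *nonresonant*, that is, $d>0$ on $\mathcal N$. Let
$$\Omega_\alpha(m)=\min\big(\{1\}\cup\{d(a):a\in\mathcal N,\ |a|\le m\}\big).$$

### Previous results

Siegel [S] proved stability under a Diophantine condition. Brjuno [B] proved it, in all dimensions, under the condition
$$\sum_{r\ge0}2^{-r}\log\frac1{\Omega_\alpha(2^r)}<\infty. \tag{B}$$
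In the other direction, stability implies $\sup_m m^{-1}\log(1/\Omega_\alpha(m))<\infty$. This is due to Cremer in one variable and to Brjuno in general; see [B, A].

Yoccoz [Y] proved that (B) is necessary for maps when $n=1$. The case of vector fields with $n=2$ follows from the work of Pérez-Marco and Yoccoz [PY]. These results give instability in higher dimension when the obstruction is inherited from such a subsystem. Herman conjectured that (B) is optimal in all dimensions ([H, Conjecture 1, p. 147]; see [P1]). The question is listed as open in [A, Remark 5.3] and [R, §3.4].

The closest recent work is by Argentieri and Corsi [AC]. Using a direction-dependent loss of analyticity, they obtained a sufficient condition weaker than Brjuno's for diffeomorphisms of tori. They suggested that a similar statement should hold for germs. They do not prove a converse.

### New results

For $k\in\mathbb N^n$ with $|k|\ge2$, put $\varepsilon_k=\min(1,\min_j d(k-e_j))$. Siegel's majorant is defined by
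$$\delta_{e_j}=1,\qquad \delta_k=\varepsilon_k^{-1}\max\{\delta_{k'}\delta_{k''}:\ k'+k''=k,\ k',k''\in\mathbb N^n\setminus\{0\}\}.$$
Put
$$P(t)=\{a^+:\ a\in\mathcal N,\ d(a)\le e^{-t}\}.$$
Define convex sets by $K_0=\mathbb R_+^n=[0,\infty)^n$ and
$$K_{j+1}=\Big\{y\in K_j:\ p\cdot y\ge 2^j+\inf_{y'\in K_j}p\cdot y'\ \text{ for all }p\in P(2^j)\Big\}.$$
A point $y$ represents the polydisc with radii $e^{-y_l}$. Thus step $j$ shrinks a Reinhardt domain just enough to reduce the supremum of each nearly resonant monomial $z^p$ by the factor $e^{-2^j}$.

A *gauge* on $\mathbb R_+^n$, or on one of its coordinate faces, is a finite, nonnegative, upper semicontinuous function $G$ that is positively homogeneous of degree one and superadditive. A gauge is concave and nondecreasing in each coordinate, so $\|G\|=\sup_{x\ne0}G(x)/|x|$ is finite.

**Theorem A.** *In both settings, for every $n\ge1$ and every nonresonant $\alpha\in\mathbb C^n$, the following are equivalent.*

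1. *$\alpha$ is stable.*
2. *$\sup_k\delta_k^{1/|k|}<\infty$.*
3. *$\bigcap_jK_j\ne\emptyset$.*
4. *There are gauges $G_0\le G_1\le\cdots$ on $\mathbb R^n_+$ with $\sup_j\|G_j\|<\infty$ and*
$$G_{j+1}(p)\ge G_j(p)+2^j\qquad\text{for all }j\ge 0,\ p\in P(2^j).$$

**Theorem B.** *Let $n\ge2$ for maps, or $n\ge3$ for vector fields. There is a stable $\alpha\in\mathbb R^n$ with*
$$\limsup_{m\to\infty} m^{-1}\log(1/\Omega_\alpha(m))>0.$$
*In particular, (B) fails. There is also a nonresonant unstable $\alpha'\in\mathbb R^n$ with $\Omega_{\alpha'}(m)\ge\Omega_\alpha(m)/48$ for all large $m$.*

So stability cannot be characterized by lower bounds on the order of magnitude of $\Omega_\alpha$. The directions of the near resonances matter.

The implication (2)⇒(1) is the classical majorant argument. The main new assertion is its converse. We do not treat Jordan blocks, and we do not claim that the nonlinearizable germs can be chosen polynomial.

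### The method

The idea comes from the renormalisation of torus flows by Lopes Dias [L], which builds on Koch [K]. There, one solves a commutator equation to eliminate the modes that involve no small divisor. On the surviving modes, a weak analytic norm controls a stronger one, so the domain of analyticity is recovered.

We use this mechanism to prove *necessity*, passing from fine scales to coarse ones. In the commutator equation we divide by a nearly resonant nonlinear term instead of by the linear part. The surviving modes are those that do not contain many copies of that term. On them, the norm of the shrunken domain controls the norm of the original domain.

We need only the infinitesimal form of the elimination, at a point where a conjugacy-invariant polynomial has maximal modulus. This avoids any analysis of cancellations in the linearizing series. The lattice automorphism of [L] is not used.

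## 2. Gauges and convex sets

**Proof of (3)⇔(4).** If (3) holds, take $G_j(x)=\inf_{y\in K_j}x\cdot y$.

Conversely, given (4), let
$$H_j=\{y:\ x\cdot y\ge G_j(x)\text{ for all }x\in\mathbb R^n_+\}.$$
Duality for upper semicontinuous concave homogeneous functions gives $G_j(x)=\inf_{y\in H_j}x\cdot y$. Clearly $H_0\subset K_0$. Suppose $H_j\subset K_j$. Then every $y\in H_{j+1}$ lies in $K_j$, and for $p\in P(2^j)$ it satisfies
$$p\cdot y\ge2^j+G_j(p)\ge2^j+\inf_{y'\in K_j}p\cdot y'.$$
So $H_{j+1}\subset K_{j+1}$. The vector with all coordinates equal to $\sup_j\|G_j\|$ lies in every $H_j$, hence in every $K_j$. ∎

**Remark 2.1.** In (4) it suffices to have gauges for $j\ge j_0$, with increments $\sigma2^j$ for a fixed $\sigma>0$. Indeed, use $G_j(x)/\sigma+2^{j_0}|x|$ for $j\ge j_0$, and $2^j|x|$ for $j<j_0$.

**Remark 2.2.** Let $m(t)=\min\{|a|:a\in\mathcal N,\ d(a)\le e^{-t}\}$, with $\min\emptyset=\infty$. By Fubini's theorem,
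$$\int_0^\infty\frac{dt}{m(t)}=\int_1^\infty\log\frac1{\Omega_\alpha(x)}\,\frac{dx}{x^2}.$$
So (B) says that $\sum_j2^j/m(2^j)<\infty$. This gives (4) with gauges proportional to $|x|$. When $n=1$ there are no other gauges, and (4) is exactly (B).

## 3. Sufficiency

**Proof of (4)⇒(2).** Let $B=\sup_j\|G_j\|$. Unfold the recursion for $\delta_k$. This gives a rooted binary tree whose $|k|$ leaves are labelled by basis vectors, with
$$\log\delta_k=\sum_{v\text{ internal}}\log(1/\varepsilon_{k_v}).$$
Here $k_v$ is the sum of the labels at or below $v$.

Fix $i\in\{1,\dots,n\}$. Let $V_j$ be the set of internal vertices with $d(k_v-e_i)\le\exp(-2^{j+1})$, and choose $J$ with $V_J=\emptyset$. Put $M_J=\emptyset$ and, by downward induction,
$$M_j=M_{j+1}\cup V_j\cup R_j.$$
The set $R_j$ is chosen as follows. For each $v\in V_j$ with no strict descendant in $M_{j+1}\cup V_j$, put in $R_j$ one leaf labelled $e_i$ below $v$, if there is one. Every $v\in M_j$ then satisfies $d(k_v-e_i)\le\exp(-2^{j+1})$.

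Regard $M_j$ as a forest under the ancestor relation. Partition the leaves outside $M_j$ into *$j$-blocks* according to their nearest ancestor in $M_j$, with one further block for the leaves having none. The *value* of a block is the sum of its labels.

Call $v\in V_j$ *good* if it has at most one child in the forest $M_j$. Let $g_j$ be the number of good vertices. The block of a good vertex has its value in $P(2^j)$:

- If $v$ has no child, then no leaf below $v$ is labelled $e_i$. The value is $k_v=(k_v-e_i)^+$.
- If $v$ has one child $v'$, the value is $k_v-k_{v'}\in\mathbb N^n\setminus\{0\}\subset\mathcal N$. Moreover $d(k_v-k_{v'})\le2\exp(-2^{j+1})\le\exp(-2^j)$.

Let $\Phi_j$ be the sum of $G_j$ over the values of the $j$-blocks. Each $j$-block lies in a $(j+1)$-block. Superadditivity and (4) therefore give $\Phi_{j+1}\ge\Phi_j+2^jg_j$. Hence
$$\sum_j2^jg_j\le\Phi_J=G_J(k)\le B|k|.$$

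We have $\#R_j\le g_j$, because a vertex that receives a leaf is good. In a forest, the vertices with at least two children are no more numerous than the childless vertices. Hence
$$\#V_j\le2g_j+\sum_{j'\ge j}g_{j'},\qquad\text{so}\qquad\sum_j2^j\,\#V_j\le4B|k|.$$
It follows that
$$\sum_{v\text{ internal}}\log^+\frac1{d(k_v-e_i)}\le2|k|+\sum_j2^{j+1}\#V_j\le(2+8B)|k|.$$
Summing over $i$ gives $\log\delta_k\le n(2+8B)|k|$. ∎

**Proof of (2)⇒(1)** (Siegel's argument). The coefficients of the formal linearization $h=\sum h_kz^k$, tangent to the identity, are computed recursively. The divisors are $e^{2\pi\mathrm ik\cdot\alpha}-e^{2\pi\mathrm i\alpha_j}$ for maps and $k\cdot\alpha-\alpha_j$ for vector fields. Their moduli are at least $\kappa_0\varepsilon_k$, for some $\kappa_0(\alpha)>0$.

After a dilation, in each degree at least 2 the moduli of the coefficients of the germ have sum at most $\kappa_0$. Then
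$$\|h_k\|_\infty\le\varepsilon_k^{-1}\sum_{r\ge2}\ \sum_{k^1+\dots+k^r=k}\|h_{k^1}\|_\infty\cdots\|h_{k^r}\|_\infty .$$
Since all $\varepsilon_{k'}\le1$, we have $\delta_{k^1}\cdots\delta_{k^r}\le\varepsilon_k\delta_k$. By induction, $\|h_k\|_\infty\le S_k\delta_k$, where $S=\sum S_kz^k$ solves
$$S=z_1+\dots+z_n+\frac{S^2}{1-S},\qquad S(0)=0.$$
The series $S$ converges by the implicit function theorem, so $h$ converges. ∎

## 4. Conjugacy-invariant polynomials

In §§4–5 we assume that $\alpha$ is stable, and we prove (4).

### 4.1. Modes

Fix a *type* $i\in\{0,1,\dots,n\}$. If $n=1$, only type 0 is needed. A *mode* is a vector $a=(a_0;a_1,\dots,a_n)\in Z\times\mathbb Z^n$ of degree $|a|:=a_1+\dots+a_n\ge1$, subject to the following restrictions.

- **Type 0.** We require $a_1,\dots,a_n\ge0$. Put
$$E=\sum_j z_j\partial_j,\quad \ell(a)=|a|,\quad r(a)=0,\quad p(a)=(a_1,\dots,a_n),\quad\mathcal C=\mathbb R^n_+.$$
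- **Type $i\ge1$.** We require $(a_1,\dots,a_n)+e_i\in\mathbb N^n$. Put
$$E=z_i\partial_i,\quad \ell(a)=a_i,\quad r(a)=a_i+1,\quad p(a)=(a_1,\dots,a_n)-a_ie_i,$$
and $\mathcal C=\{x\in\mathbb R^n_+:x_i=0\}$.

In both cases $p$ and $\ell$ are additive, $p(a)\in\mathcal C$, and
$$|p(a)|\le2|a|,\qquad|\ell(a)|\le|a|,\qquad0\le r(a)\le2|a|.$$
Put $\omega(a)=a_0+\sum_{j\ge1}a_j\alpha_j$. This is nonzero by nonresonance. The set $P(t)$ is the union over all types of the sets
$$P^i(t)=\{p(q):\ q\text{ a mode},\ r(q)=0,\ |\omega(q)|\le e^{-t}\}.$$
It suffices to prove (4) for each type separately, with $P^i$ in place of $P$ and with gauges on $\mathcal C$. One then composes these gauges with the coordinate projections and adds them. From now on the type is fixed.

For $\phi\in\mathbb R/\mathbb Z$, define
$$L_a=e^{2\pi\mathrm ia_0\phi}z_1^{a_1}\cdots z_n^{a_n}E,\qquad D=\frac1{2\pi\mathrm i}\partial_\phi+\sum_j\alpha_jz_j\partial_j.$$
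In the vector field setting the variable $\phi$ is omitted. We have
$$[D,L_a]=\omega(a)L_a,\qquad[L_b,L_a]=(\ell(a)-\ell(b))L_{a+b}.$$
The last coefficient vanishes whenever $a+b$ is not a mode.

Let $\mathfrak g$ be the Lie algebra of formal sums $\sum f_aL_a$ with finitely many terms in each degree. For $f\in\mathfrak g$ there is a formal change of variables $h_f(\phi,z)=z+O(z^2)$ with
$$h_f^*(D+f)=D.$$
To construct it, remove the terms $f_aL_a$ of lowest degree by the time-one flow of $\sum f_aL_a/\omega(a)$, and repeat. In particular, $h_f^*$ preserves $\mathfrak g$. By nonresonance, $h_f$ is unique among formal series that are tangent to the identity and have smooth periodic coefficients.

For a mode $c$ and $f,g\in\mathfrak g$, define
$$T_c(f,g)=\text{the coefficient of }L_c\text{ in }h_f^*g.$$
We restrict $f$ and $g$ to be supported, respectively, on
$$\mathcal A_0=\{a:|\omega(a)|\le|a|\},\qquad\mathcal A_1=\{a:|\omega(a)-\omega(c)|\le|a|\}.$$
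Let $\mathcal A$ be the **disjoint** union of these sets. Write $F=(F_a)_{a\in\mathcal A}$ for the coefficients of the pair $(f,g)$. Put $\hat\omega=\omega$ on $\mathcal A_0$ and $\hat\omega=\omega-\omega(c)$ on $\mathcal A_1$.

We add elements of $\mathcal A$ by the rules $\mathcal A_0+\mathcal A_0\subset\mathcal A_0$ and $\mathcal A_0+\mathcal A_1\subset\mathcal A_1$. A sum is undefined if it is not a mode, or if both summands lie in $\mathcal A_1$. Terms involving undefined sums are omitted. The function $\hat\omega$ is additive. There are $O(m^n)$ elements of $\mathcal A$ of degree $m$, uniformly in $c$.

The function $T_c(F)$ is a polynomial in finitely many variables, and it is linear in $g$. Dilating $z$ shows that it is weighted homogeneous of degree $|c|$ when $F_a$ has weight $|a|$. Also $T_c(0,L_c)=1$. Write $\partial_a=\partial/\partial F_a$.

**Lemma 4.1 (commutator identity).** *For every $a\in\mathcal A$,*
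$$\hat\omega(a)\,\partial_aT_c+\sum_{b\in\mathcal A}(\ell(a)-\ell(b))\,F_b\,\partial_{a+b}T_c=0.$$

*Proof.* Let $a\in\mathcal A_0$, and let $\psi$ be the flow of $L_a$. Pulling back both $D+f$ and $g$ by $\psi$ replaces $h_f$ by $\psi^{-1}\circ h_f$, so it leaves $T_c$ unchanged. Hence the derivative of $T_c$ in the direction $([D+f,L_a],[g,L_a])$ vanishes. This is the identity.

Let $a\in\mathcal A_1$. From $h_f^*[D+f,L_a]=[D,h_f^*L_a]$ we get
$$T_c(f,[D+f,L_a])=\omega(c)\,T_c(f,L_a).$$
By linearity in $g$, this is again the identity. ∎

The next lemma is our only use of stability. It exploits polynomial dependence on parameters, in the manner of Ilyashenko [I] and Pérez-Marco [P2].

**Lemma 4.2.** *There is $B>0$ such that $|T_c(F)|\le e^{B|c|}$ for all modes $c$ and all $F$ with $\sup_a|F_a|\le1$.*

*Proof.* Let $f\in\ell^\infty(\mathcal A_0)$. Since $a_0=O(|a|)$ on $\mathcal A_0$, the field $f$ is smooth in $\phi$ and holomorphic on the open unit polydisc.

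In the vector field setting, $h_f$ converges by stability. In the map setting, $2\pi\mathrm i(D+f)$ defines a periodic differential equation with real time $\phi$. Let $\Phi_\phi$ be its solution operator from time $0$. The germ $\Phi_1$ has linear part $\Lambda$. By stability, $\Phi_1\circ h=h\circ\Lambda$ for a holomorphic germ $h$ tangent to the identity. The family
$$\Phi_\phi\circ h\circ\operatorname{diag}(e^{-2\pi\mathrm i\alpha_j\phi})$$
is periodic in $\phi$ and pulls $D+f$ back to $D$. By uniqueness it equals $h_f$.

In either setting there is therefore a small polydisc, independent of $\phi$, on which $h_f$ takes values in the unit polydisc and $(\partial_zh_f)^{-1}$ is bounded. There the fields $h_f^*L_b$ are bounded uniformly in $b$. By Cauchy's estimates, the closed sets
$$\{f\in\ell^\infty(\mathcal A_0):\ |T_c(f,L_b)|\le M^{|c|}\text{ for all modes }b,c\},\qquad M=1,2,\dots,$$
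cover $\ell^\infty(\mathcal A_0)$. By Baire's theorem, one of them contains a ball, say of radius $\rho$.

The polynomial $T_c(\cdot,L_b)$ has degree at most $|c|$. Restricting to complex lines through the centre shows that it is bounded by $(MR/\rho)^{|c|}$ on the concentric ball of radius $R\ge\rho$. Choose $R$ so that this ball contains the unit ball. Finally, sum over the $O(|c|^{n+1})$ elements $b\in\mathcal A_1$ with $|b|\le|c|$. ∎

### 4.2. A convex functional

For $w:\mathcal A\to\mathbb R$, put
$$\Psi_c(w)=\log\max\{|T_c(F)|:\ |F_a|\le e^{w(a)}\text{ for all }a\}.$$

**Lemma 4.3.**

(a) *$\Psi_c$ is nondecreasing and convex, and $\Psi_c(w+\lambda|\cdot|)=\Psi_c(w)+\lambda|c|$ for $\lambda\in\mathbb R$.*

(b) *$\Psi_c(0)\le B|c|$. Also $\Psi_c(w)\ge w(c)$, where $c$ is regarded as an element of $\mathcal A_1$.*

(c) *The maximum is attained at a point $F$ with $|F_a|=e^{w(a)}$ for all $a$. At that point the numbers $\mu_a=F_a\partial_aT_c/T_c$ are real and nonnegative. They satisfy $\sum_a|a|\mu_a=|c|$ and, for every $w'$,*
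$$\Psi_c(w')\ge\Psi_c(w)+\sum_a\mu_a\,(w'(a)-w(a)). \tag{4.1}$$

*Proof.* Convexity is Hadamard's three-circles theorem for polydiscs. The rest of (a) and (b) follows from homogeneity, Lemma 4.2 and $T_c(0,L_c)=1$.

By the maximum principle, the maximum is attained on the distinguished boundary. Varying the argument of $F_a$ shows that $\mu_a$ is real. Decreasing its modulus shows that $\mu_a\ge0$. Euler's identity gives $\sum|a|\mu_a=|c|$.

Put $v=w'-w$. Evaluating $T_c$ at $(F_ae^{xv(a)})_a$ gives
$$\Psi_c(w+xv)\ge\Psi_c(w)+x\sum_a\mu_av(a)+o(x)\qquad(x\downarrow0).$$
Convexity now gives (4.1). ∎

### 4.3. Weights

We use a soft version of the resonant cone of [L]. For $\theta\ge0$ and $r\in\mathbb N$, let
$$\Pi(\theta,r)=e^{-\theta}\sum_{j=0}^r\frac{\theta^j}{j!}.$$
This is the probability that a Poisson variable of mean $\theta$ is at most $r$. It decreases with $\theta$, and
$$\Pi(\theta+\theta',r+r')\ge\Pi(\theta,r)\,\Pi(\theta',r'), \tag{4.2}$$
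$$\theta\,\Pi(\theta,r-1)\le r\,\Pi(\theta,r)\quad(r\ge1), \tag{4.3}$$
$$\Pi(\theta,r)\le2^re^{-\theta/2}. \tag{4.4}$$
The first inequality follows by adding independent Poisson variables. The other two follow by comparing series term by term.

Put $A=n+3$. For a gauge $G$ on $\mathcal C$ and $u,t>0$, define
$$\theta(a)=e^t|\hat\omega(a)|,\qquad\Pi_a=\Pi(\theta(a),r(a)),$$
$$w_{G,u,t}(a)=G(p(a))-u-A\log|a|+\log\Pi_a.$$
Write $\Psi_c(G,u,t)=\Psi_c(w_{G,u,t})$. This is convex and nondecreasing in $G$, and nonincreasing in $u$ and in $t$.

## 5. The renormalisation step and necessity

**Proposition 5.1.** *There are $\sigma,\eta,t_0>0$, depending only on $n$ and $B$, with the following property. For every $t\ge t_0$ and every gauge $G$ on $\mathcal C$, there is a gauge $G^+\ge G$ such that*
$$G^+(p)\ge G(p)+\sigma t\qquad\text{for all }p\in P^i(t), \tag{5.1}$$
*and, for every mode $c$,*
$$\Psi_c(G^+,t,t)\le\Psi_c(G,t/2,t/2)+7t^{-\eta}(1+\|G^+\|)\,|c|. \tag{5.2}$$

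**Proof of (1)⇒(4), assuming the proposition.** Choose $j_0$ with $2^{j_0}\ge t_0$ and $7\sum_{j\ge j_0}2^{-j\eta}\le\frac12$. Put $G_{j_0}=0$, and let $G_{j+1}=G_j^+$ be given by the proposition with $t=2^j$. Telescoping (5.2) and using Lemma 4.3(b), we get for $J>j_0$
$$G_J(p(c))-2^{J-1}-A\log|c|\le\Psi_c(G_J,2^{J-1},2^{J-1})\le\Big(B+\tfrac12(1+\|G_J\|)\Big)|c|.$$
Here we used $\Pi_c=1$, which holds because $\hat\omega(c)=0$ for $c\in\mathcal A_1$.

Take $c=(0;Mx)$, where $x\in\mathcal C$ is a nonzero integer vector, and let $M\to\infty$. This gives
$$G_J(x)\le\big(B+\tfrac12(1+\|G_J\|)\big)|x|.$$
By homogeneity and monotonicity, the same bound holds on all of $\mathcal C$. Hence $\|G_J\|\le2B+1$ for every $J$. Together with (5.1) and Remark 2.1, this proves (4). ∎

The rest of this section proves Proposition 5.1. Throughout, $t$ is large in terms of $n$ and $B$, and constants $C$ depend only on $n$ and $B$. Put
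$$\eta=\frac1{4n(n+2)},\qquad\rho=t^{-\eta},\qquad s=t^{1/4},\qquad\gamma=\frac1{2\sqrt{n+1}},\qquad\kappa=\frac\gamma8.$$

### 5.1. A small set of resonances

Consider the vectors $p\in P^i(t)$ with $|p|\le t^{1+\eta}$. Put two of them in the same group if they have the same support and, on that support, the same values $\lfloor\log p_j/\log(1+\rho)\rfloor$. There are at most $(Ct^\eta\log t)^n$ groups.

Choose one vector from each group and write it as $p(q)$, as in the definition of $P^i(t)$. This gives a finite set $Q\subset\mathcal A_0$ with
$$(\#Q)^{n+2}\le t^{1/2},\qquad |q|\le t^2,\quad r(q)=0,\quad\theta(q)\le1\quad(q\in Q). \tag{5.3}$$

For each subset $S\subset Q$ with $n+2$ elements, choose a Euclidean unit vector $v^S\in\mathbb R^S$ with
$$\sum_qv^S_q\,p(q)=0,\qquad\sum_qv_q^S=0.$$
Then choose numbers $\xi_q\in[0,t^{7/8}]$ such that
$$\Big|\sum_{q\in S}v_q^S\big(G(p(q))-\xi_q\big)\Big|>s\qquad\text{for all }S. \tag{5.4}$$
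Such numbers exist: for independent uniform $\xi_q$, the probability that (5.4) fails is at most $t^{1/2}\cdot2s\sqrt{n+2}\;t^{-7/8}<1$.

### 5.2. Interpolating gauges

For $\tau\ge0$, put $\beta_q=G(p(q))+\tau-\xi_q$. Let $N$ be a continuous, nonnegative, sublinear function on $\mathbb R_+^Q$. For $x\in\mathcal C$, define
$$\Gamma_{\tau,N}(x)=\max_m\Big\{G\Big(x-\sum_qm_q\,p(q)\Big)+\sum_qm_q\beta_q-sN(m)\Big\}. \tag{5.5}$$
The maximum is over $m\in\mathbb R_+^Q$ with $\sum m_qp(q)\le x$ coordinatewise. Such $m$ satisfy $\sum m_q\le|x|$.

By compactness, the maximum is attained and is upper semicontinuous in $x$. Adding maximizers shows that it is superadditive. So $\Gamma_{\tau,N}$ is a gauge. Taking $m=0$ for the lower bound, and using superadditivity of $G$ for the upper bound, we get
$$G\le\Gamma_{\tau,N}\le G+\tau|\cdot|. \tag{5.6}$$
Write $\Gamma_\tau$ for the gauge obtained from $N(m)=\|m\|_2$. Thus $\Gamma_0=G$.

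We will divide by one resonant term at a time, so that term must dominate the others. Let $I\subset Q$. Say that $q\in I$ *dominates* $y\in\mathbb R_+^Q$ if
$$y_q>\gamma\qquad\text{and}\qquad y_q>y_{q'}+\gamma\quad\text{for all }q'\in I\setminus\{q\}.$$
Let $Y_I$ be the set of $y\in\mathbb R_+^Q$ with $\|y\|_2\le1$ that no $q\in I$ dominates. It contains $0$. Put
$$H_I(m)=\sup_{y\in Y_I}m\cdot y,\qquad N_I=(1-\kappa)\|\cdot\|_2+\kappa H_I,\qquad\Gamma^I_\tau=\Gamma_{\tau,N_I}.$$
Since $0\le H_I\le\|\cdot\|_2$, we have $\Gamma_\tau^I\ge\Gamma_\tau$.

**Lemma 5.2 (averaging).** *With $\sigma_0=2^{-n-2}\kappa\gamma^3$,*
$$\Gamma_{\tau+\sigma_0s}\le2^{-\#Q}\sum_{I\subset Q}\Gamma_\tau^I.$$

*Proof.* Let $m$ be a maximizer for $\Gamma_{\tau+\sigma_0s}(x)$. Its support has at most $n+1$ elements. Otherwise it contains some $S$, and by (5.4) one of the vectors $m\pm\epsilon v^S$ gives a larger value for small $\epsilon>0$.

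We claim that
$$2^{-\#Q}\sum_IN_I(m)\le\|m\|_2-\sigma_0\sum_qm_q. \tag{5.7}$$
Using this $m$ in (5.5) for each $I$ then proves the lemma.

We may assume $m\ne0$. Put $v=m/\|m\|_2$ and choose $q$ with $v_q\ge2\gamma$. A proportion at least $2^{-n-1}$ of the sets $I$ meet the support of $m$ exactly in $\{q\}$.

Take such an $I$ and any $y\in Y_I$. Either $y_q\le\gamma$, or $y_q\le y_{q'}+\gamma$ for some $q'$ with $v_{q'}=0$. In both cases $\|y-v\|_2^2\ge\gamma^2/2$, so $y\cdot v\le1-\gamma^2/4$. Therefore $N_I(m)\le(1-\kappa\gamma^2/4)\|m\|_2$.

For all other $I$ we have $N_I(m)\le\|m\|_2$. Since $\|m\|_2\ge2\gamma\sum m_q$, (5.7) follows. ∎

### 5.3. Elimination and recovery of the domain

**Lemma 5.3.** *For $0\le\tau\le t$, $t/2\le u\le t$, $I\subset Q$ and every mode $c$,*
$$\Psi_c(\Gamma_\tau^I,u,t)\le\Psi_c(\Gamma_\tau,u-s,t)+t^{-2}(1+\|G\|)\,|c|.$$

*Proof.* Write $\Gamma=\Gamma_\tau$ and $\Gamma^I=\Gamma^I_\tau$. Let $\mathbf 1_q$ denote the basis vectors of $\mathbb R^Q$. Define
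$$W(a)=\begin{cases}\max\{\Gamma^I(p(a)),\beta_a\},&a\in I\subset\mathcal A_0,\\ \Gamma^I(p(a)),&a\in\mathcal A\setminus I,\end{cases}$$
$$w(a)=W(a)-u-A\log|a|+\log\Pi_a.$$
Then $\Psi_c(\Gamma^I,u,t)\le\Psi_c(w)$. Take $F$ and $\mu$ from Lemma 4.3(c) for this $w$. Note that the choice $m=\mathbf 1_q$ in (5.5) gives
$$\beta_q\le\Gamma(p(q))+s. \tag{5.8}$$

Call $k\in\mathcal A$ *bad* if $W(k)>\Gamma(p(k))+s$. We will show that $\mu$ gives very little weight to the bad modes.

**Step 1: a bound for the cutoff.** By (5.6), (5.8) and $s\le u$,
$$w(a)-\log\Pi_a\le2(\|G\|+t)|a|.$$
Also $\Psi_c(w)\ge w(c)\ge-(t+A)|c|$. Apply (4.1) with $w'(a)=w(a)-\log\Pi_a$, and bound $\Psi_c(w')$ by Lemma 4.3(a,b). This gives
$$\sum_a\mu_a\log(1/\Pi_a)\le Ct(1+\|G\|)\,|c|. \tag{5.9}$$

**Step 2: a bad mode has a dominant resonance.** Let $k$ be bad. By (5.8), $W(k)=\Gamma^I(p(k))$. Let $m$ be a maximizer for this value. Using the same $m$ for $\Gamma$ gives
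$$s<W(k)-\Gamma(p(k))\le s\kappa\big(\|m\|_2-H_I(m)\big)\le2s|k|. \tag{5.10}$$
So $\|m\|_2>8/\gamma$, and $y=m/\|m\|_2$ does not lie in $Y_I$. Choose $q=q(k)\in I$ dominating $y$. Then $m_q>8$, and hence $p(k)\ge8p(q)$.

Let $v$ be $-\mathbf 1_q$, or $-\mathbf 1_q+\mathbf 1_{q'}$ with $q'\in I\setminus\{q\}$. Then
$$\|m+v\|_2\le\|m\|_2+y\cdot v+\frac{\|v\|_2^2}{2\|m\|_2}\le\|m\|_2-\frac{7\gamma}8,\qquad H_I(m+v)\le H_I(m)+1.$$
Since $\kappa=\gamma/8\le1/8$, it follows that
$$N_I(m+v)\le N_I(m)-\gamma/2. \tag{5.11}$$

Put $a=k-q$. Then $p(a)\ge7p(q)$, and in type $i\ge1$ we also have $a_i=k_i+1\ge0$. So $a$ is a mode, with
$$|a|\ge7|q|,\qquad|a|\le|k|\le\tfrac87|a|.$$
The integer $\Delta=\ell(a)-\ell(q)$ is positive. More precisely,
$$\Delta\ge|k|/2\quad\text{in type }0,\qquad\Delta=r(a)=r(k)+1\quad\text{in type }i\ge1. \tag{5.12}$$

Suppose first that $a$ does not belong to the part $\mathcal A_0$ or $\mathcal A_1$ that contains $k$. Then $|\hat\omega(k)|\ge|a|-1\ge|k|/2$. By (4.4), for large $t$,
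$$|k|\le5e^{-t}\log(1/\Pi_k). \tag{5.13}$$
These bad modes are controlled by (5.9). In Step 3 we treat the remaining ones, and regard $a$ as an element of the same part of $\mathcal A$ as $k$.

**Step 3: division by the dominant term.** We claim that
$$W(a)+W(q)\ge W(k)+\gamma s/2, \tag{5.14}$$
$$W(a+b)+W(q)\ge W(k)+W(b)+\gamma s/2\qquad(b\in\mathcal A\setminus\{q\}). \tag{5.15}$$
Using $m-\mathbf 1_q$ in (5.5), together with (5.11), gives
$$\Gamma^I(p(a))+\beta_q\ge W(k)+\gamma s/2.$$
This proves (5.14). By superadditivity it also proves (5.15) whenever $W(b)=\Gamma^I(p(b))$. Otherwise $b=q'\in I\setminus\{q\}$ and $W(b)=\beta_{q'}$. In that case, use $m-\mathbf 1_q+\mathbf 1_{q'}$ in (5.5) at the point $p(a+b)$, and apply (5.11) again.

Now apply Lemma 4.1 with index $a$ at the maximum point $F$. The term $b=q$ equals $\Delta F_q\partial_kT_c$. Since $|\partial_bT_c|=\mu_be^{-w(b)}|T_c|$ for all $b$, we obtain
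$$\Delta\mu_k\le|\hat\omega(a)|\,e^{w(k)-w(q)-w(a)}\mu_a+\sum_{b\ne q}|\ell(a)-\ell(b)|\,e^{w(k)+w(b)-w(q)-w(a+b)}\mu_{a+b}. \tag{5.16}$$
We multiply by $|k|/\Delta$ and estimate each term. By (5.3), $\Pi_q\ge e^{-1}$.

*The first term.* By (5.14), $u\le t$ and $|a|\le|k|$, it becomes at most
$$e\,|q|^Ae^{-\gamma s/2}\;\frac{|k|\,\theta(a)\,\Pi_k}{\Delta\,\Pi_a}\;\mu_a.$$
Since $\theta(a)\le\theta(k)+1$, (4.2) gives $\Pi_k\le e\,\Pi(\theta(a),r(k))$. In type 0, (5.12) shows that the displayed fraction is at most $2e\,\theta(a)=2e\log(1/\Pi_a)$. In type $i\ge1$, (5.12) and (4.3) show that it is at most $e|k|\le2e|a|$.

*The term with index $b$.* We have $r(a+b)=r(k)+r(b)$ and $\theta(a+b)\le\theta(k)+\theta(b)+1$. So (4.2) gives
$$\frac{\Pi_k\Pi_b}{\Pi_q\Pi_{a+b}}\le e^2.$$
The logarithmic parts of the weights contribute the factor
$$\Big(\frac{|q|\,|a+b|}{|k|\,|b|}\Big)^A\le(2|q|)^A\min(|a|,|b|)^{-A}.$$
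Finally, since $\Delta\ge1$,
$$\frac{|k|\,|\ell(a)-\ell(b)|}{\Delta}\le|k|(1+|q|+|b|)\le6|q|\,|a+b|\min(|a|,|b|).$$

Combining these bounds with (5.15) and $|q|\le t^2$, we get
$$|k|\mu_k\le Ct^{2A+2}e^{-\gamma s/2}\Big[\big(|a|+\log(1/\Pi_a)\big)\mu_a+\sum_b\frac{|a+b|\,\mu_{a+b}}{\min(|a|,|b|)^{A-1}}\Big]. \tag{5.17}$$

**Step 4: summation.** The map $k\mapsto k-q(k)$ is at most $\#Q$-to-one. For a fixed value of $a+b$, either summand determines the other. So the sum of $\min(|a|,|b|)^{1-A}$ over all decompositions of that value is at most
$$2\sum_{b\in\mathcal A}|b|^{-n-2}\le C.$$
Sum (5.17), and (5.13) multiplied by $\mu_k$, over the respective bad modes. Using (5.9) and $\sum|a|\mu_a=|c|$, we obtain
$$\sum_{k\text{ bad}}|k|\mu_k\le C\big(e^{-t}+\#Q\;t^{2A+2}e^{-\gamma s/2}\big)\,t\,(1+\|G\|)\,|c|\le\frac{(1+\|G\|)\,|c|}{2s\,t^2}$$
for large $t$, because $s=t^{1/4}$.

The function $w_{\Gamma,u-s,t}-w$ is nonnegative at every mode that is not bad. By (5.10), it is at least $-2s|k|$ at a bad mode $k$. So (4.1) gives
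$$\Psi_c(\Gamma,u-s,t)\ge\Psi_c(w)-t^{-2}(1+\|G\|)\,|c|.$$
This proves the lemma. ∎

### 5.4. Proof of Proposition 5.1

Lemma 5.2, the convexity and monotonicity of $\Psi_c$, and Lemma 5.3 give
$$\Psi_c(\Gamma_{\tau+\sigma_0s},u,t)\le\Psi_c(\Gamma_\tau,u-s,t)+t^{-2}(1+\|G\|)\,|c|.$$
Let $M=\lfloor t/(2s)\rfloor$. Apply this inequality with $\tau=l\sigma_0s$ and $u=t/2+(l+1)s$, for $l=0,\dots,M-1$. Writing $\Gamma=\Gamma_{M\sigma_0s}$, and using $\Gamma_0=G$ and monotonicity in the last two arguments, we get
$$\Psi_c(\Gamma,t,t)\le\Psi_c(G,t/2,t/2)+t^{-1}(1+\|G\|)\,|c|. \tag{5.18}$$
Put $\sigma=\sigma_0/4$. By (5.8), for large $t$ and all $q\in Q$,
$$\Gamma(p(q))\ge G(p(q))+M\sigma_0s-t^{7/8}-s\ge G(p(q))+\sigma t.$$

Define
$$G^+=(1+\rho)^2\,\Gamma+\rho\,|\cdot|.$$
This is a gauge, it satisfies $G^+\ge G$, and it does not depend on $c$.

Let $p\in P^i(t)$. If $|p|>t^{1+\eta}$, then $G^+(p)\ge G(p)+t$. Otherwise $p$ lies in the group of some $p(q)$, so $p(q)\le(1+\rho)p$ and $p\le(1+\rho)p(q)$. Hence
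$$G^+(p)\ge(1+\rho)\Gamma(p(q))\ge(1+\rho)G(p(q))+\sigma t\ge G(p)+\sigma t.$$
This proves (5.1).

Finally, $G^+(p(a))-\Gamma(p(a))\le6\rho(1+\|G^+\|)|a|$ for all $a$. So (5.2) follows from (5.18) and Lemma 4.3(a). This completes the proof of Proposition 5.1, and of Theorem A. ∎

## 6. Consequences

### 6.1. Near resonances with nearly constant direction

**Corollary 6.1.** *Let $q_r\in\mathbb N^n\setminus\{0\}$ and $t_r=\log(1/d(q_r))$, with $t_1\ge1$ and $t_{r+1}\ge2t_r$. Suppose that, coordinatewise,*
$$\frac{q_{r+1}}{|q_{r+1}|}\ge e^{-\epsilon_r}\frac{q_r}{|q_r|},\qquad\text{where }\epsilon_r\ge0\text{ and }\sum_r\epsilon_r<\infty.$$
*If $\sum_rt_r/|q_r|=\infty$, then $\alpha$ is unstable.*

*Proof.* Suppose (4) holds. The integers $j_r=\lfloor\log_2t_r\rfloor$ increase strictly, and $q_r\in P(2^{j_r})$. So the numbers $y_r=G_{j_r+1}(q_r)/|q_r|$ satisfy
$$y_{r+1}\ge e^{-\epsilon_r}y_r+\frac{t_{r+1}}{2|q_{r+1}|}.$$
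They are therefore unbounded, which contradicts (4). ∎

### 6.2. Proof of Theorem B

Write $\|x\|_{\mathbb Z}=\operatorname{dist}(x,\mathbb Z)$, and let $\beta=(\sqrt5-1)/2$. Recall that $\|m\beta\|_{\mathbb Z}\ge1/(3|m|)$ for every integer $m\ne0$, and that $\|\varphi\beta\|_{\mathbb Z}\le1/\varphi$ for every Fibonacci number $\varphi$.

Choose Fibonacci numbers $\varphi_1\ge100$ and $\varphi_{r+1}\in[e^{b_r},2e^{b_r}]$, where $b_r=\varphi_1+\dots+\varphi_r$. Then $e^{b_r}\le b_{r+1}\le3e^{b_r}$. Let $\chi_r$ be $\varphi_r\beta$ minus its nearest integer, and put $\alpha_1=-\sum_r\chi_r$. Since $\alpha_1+b_r\beta\equiv-\sum_{r'>r}\chi_{r'}\pmod1$, we have
$$\tfrac18e^{-b_r}\le\zeta_r:=\|\alpha_1+b_r\beta\|_{\mathbb Z}\le2e^{-b_r}\le6/b_{r+1}.$$

**Claim.** *Let $(x,y)\in\mathbb Z^2\setminus\{0\}$ and $M=|x|+|y|$. At least one of the following holds:*

- *$\|x\alpha_1+y\beta\|_{\mathbb Z}\ge1/(6b_1M^5)$;*
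- *for some $r$, $y=xb_r$ and $\|x\alpha_1+y\beta\|_{\mathbb Z}\ge e^{-b_r}/8$.*

Let $r\ge1$ be least with $M^4\le b_{r+1}$. Then $b_r\le b_1M^4$. Since $36b_r\le b_{r+1}^{1/2}$, we also have $|x|\zeta_r\le1/(6Mb_r)$. If $y\ne xb_r$, then
$$\|x\alpha_1+y\beta\|_{\mathbb Z}\ge\|(y-xb_r)\beta\|_{\mathbb Z}-|x|\zeta_r\ge\frac1{6Mb_r}.$$
If $y=xb_r$, then $x\neq0$ and the distance equals $|x|\zeta_r$. This proves the claim.

**The stable vector.** For maps take $\alpha=(\alpha_1,\beta,\dots,\beta)$. For vector fields take $\alpha=(\alpha_1,\beta,\dots,\beta,-1)$.

Given $a\in\mathcal N$, let $x=a_1$, and let $y$ be the sum of the coordinates of $a$ that multiply $\beta$. The case $(x,y)=0$ occurs only for vector fields, and then $d(a)=|a|\ge1$. Otherwise $d(a)\ge\|x\alpha_1+y\beta\|_{\mathbb Z}>0$, and $|x|+|y|\le3|a|$. In particular, $\alpha$ is nonresonant.

Suppose $d(a)\le e^{-t}$ with $t$ large, and put $p=a^+$. The first alternative of the claim gives $|p|\ge t^2$. In the second alternative, $y\ge-1$ forces $x\ge1$, and $t\le b_r+\log8\le2b_r$. Hence $p_1\ge1$ and $|p|\ge p_1b_r\ge tp_1/2$.

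Consider the increasing, uniformly bounded sequence of gauges
$$G_j(v)=\min(2^jv_1,\,4|v|)+(2-2^{1-j})|v|,$$
and let $t=2^j$. In the first alternative, the second summand contributes at least $2^j$ to $G_{j+1}(p)-G_j(p)$. In the second alternative, the first summand contributes $2^jp_1\ge2^j$. By Remark 2.1 and Theorem A, $\alpha$ is stable.

Now take $a=e_1+b_re_2$. For vector fields, add $e_n$ times the integer nearest to $\alpha_1+b_r\beta$. Then $|a|\le2b_r$ and $d(a)=\zeta_r$, so
$$\Omega_\alpha(2b_r)\le2e^{-b_r}. \tag{6.1}$$
This proves the first assertion.

**The unstable vector.** Choose an irrational $\vartheta\in(0,1)$ whose convergents $s'_r/s_r$ satisfy $3b_r\le s_r\le4b_r$ for all $r\ge1$. The partial quotients can be chosen successively, because $4b_r\le b_{r+1}$. Then
$$\tfrac1{24}e^{-b_r}\le\frac1{2s_{r+1}}\le\|s_r\vartheta\|_{\mathbb Z}\le e^{-b_r}.$$
For maps take $\alpha'=(\vartheta,\dots,\vartheta)$ and $q_r=s_re_1$. For vector fields take $\alpha'=(\vartheta,\dots,\vartheta,-1)$ and $q_r=s_re_1+s_r'e_n$.

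In both cases $\alpha'$ is nonresonant. We have $b_r\le t_r\le b_r+\log24$, $|q_r|\le8b_r$ and $|s_r'/s_r-\vartheta|\le s_r^{-2}$. So Corollary 6.1 applies, and $\alpha'$ is unstable.

Finally, let $2b_r\le m<2b_{r+1}$. Then $m+1<s_{r+1}$. The best approximation property of convergents and (6.1) give
$$\Omega_{\alpha'}(m)\ge\|s_r\vartheta\|_{\mathbb Z}\ge\tfrac1{24}e^{-b_r}\ge\tfrac1{48}\Omega_\alpha(m).$$
This proves the second assertion. ∎
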